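\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\bD}{\bar D}
\newcommand{\bz}{\bar z}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Multiplicity of eigenvalues on a closed surface]
{Multiplicity of eigenvalues of Laplace and magnetic
Schr\"odinger operators on a closed surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $k$-th Laplace eigenvalue of a closed orientable
surface of genus $g$ has multiplicity at most $k+2g+3$, and at most
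$k/2+O(g)$ if the curvature is nonpositive. The first bound also
holds in a magnetic field, for every eigenvalue lying above the
field. For such eigenvalues the maximal multiplicity is exactly
$k+2$ on the sphere and is $k+O(g)$ in positive genus.
\end{abstract}

\maketitle

Let $M$ be a closed connected oriented Riemannian surface of genus
$g$ and Gaussian curvature $K$. Let $\nabla$ be a unitary connection
on a Hermitian line bundle over $M$, with magnetic field $B$, and let
$U$ be a real function. All data are smooth. We write
$\lambda_0\le\lambda_1\le\dots$ for the eigenvalues of
$\nabla^*\nabla+U$ and $m_k$ for the multiplicity of $\lambda_k$.
An eigenvalue $\lambda$ is said to lie \emph{above the field} if
$\lambda>U+|B|$ everywhere on $M$. Every nonzero eigenvalue of the
Laplace--Beltrami operator has this property.

The problem of how large $m_k$ can be on a given surface goes back to
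Cheng \cite{Ch}; a survey is given in \cite{BH}. For the trivial
connection, Besson \cite{Be} proved $m_k\le 2k+4g+1$. Nadirashvili
\cite{Na} lowered this to $2k+4$ for $g=1$ and to $2k+4g-1$ for
$g\ge2$, and S\'evennec \cite{Se} showed that $m_1\le 2g+3$ for
$g\ge2$. These proofs use nodal sets. Recently Chen, Long and Zhang
\cite{CLZ} obtained the sharp bound $m_k\le k+1$, $k\ge2$, for
Schr\"odinger operators on the sphere. They use the stream function
of a pair of eigenfunctions, which in positive genus is multivalued.
In a magnetic field the nodal arguments are not available, and there
is no bound even for $m_0$ in terms of the genus \cite{CT}; see also
\cite{BCC,Er}.

We show that on every orientable surface the coefficient $2$ of $k$
can be replaced by $1$ for the Laplacian, and more generally for all
eigenvalues above the field. In the latter class this coefficient is
optimal. The proof does not involve nodal sets. As in \cite{PPW}, the
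test sections are products of eigenfunctions with auxiliary
functions, and as in \cite{YY} these come from a meromorphic function
of small degree. We denote by $\delta$ the least degree of a
nonconstant meromorphic function on $M$. It is known that
$\delta\le(g+3)/2$ \cite[Ch.~V]{ACGH}.

Section 1 contains the bound
$$m_k\le k+\tfrac13(2g+8\delta-2)$$
for eigenvalues above the field, together with its version for vector
bundles. In Section 2 we use Laplace transformations to replace $k$
by $k/j$ under further positivity conditions. For the Laplacian this
gives $m_k\le k/2+g-1+9\delta$ whenever $\lambda_k>2\max K$, and
$m_k=O(\sqrt{kg}+g)$ uniformly over all hyperbolic surfaces. In
Section 3 the bounds are compared with the Landau levels. This
determines the maximal multiplicity above the field exactly on the
sphere, and up to a term depending only on $g$ on the other
orientable surfaces.

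\section{Multiplicity of an eigenvalue above the field}

Let $\E$ be a Hermitian vector bundle of rank $r$ over $M$ with a
unitary connection $\nabla$, and let $V$ be a Hermitian endomorphism
of $\E$. We consider the operator
$$L=\nabla^*\nabla-V$$
and its quadratic form $Q$ on the Sobolev space $H^1$. Denote by
$\nul L$ the dimension of its kernel and by $\ind L$ the number of
its negative eigenvalues. Dimensions and linear conditions are
counted over $\mathbb C$, and Hermitian products are linear in the
first argument. If $V=\lambda_k-U$, then $\nul L=m_k$ and
$\ind L\le k$.

Let $z=x+iy$ be a holomorphic coordinate in which the metric is
$\rho|dz|^2$. Put $D=\nabla_{\partial/\partial z}$ and
$\bD=\nabla_{\partial/\partial\bz}$, so that
$\partial_z\ip uv=\ip{Du}v+\ip u{\bD v}$. The magnetic field is the
Hermitian endomorphism $B$ defined by $D\bD-\bD D=\rho B/2$. With
$V_\pm=V\pm B$ we have
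\begin{equation}\label{fact}
\rho L=-4\bD D-\rho V_+=-4D\bD-\rho V_-.
\end{equation}
Hence, for $u,v\in\ker L$ and a function $\kappa$,
\begin{gather}
\rho L(\kappa u)=-4(\kappa_{z\bz}u+\kappa_z\bD u+\kappa_{\bz}Du),
\label{prod}\\
\partial_{\bz}\ip{Du}v=\partial_z\ip u{Dv},\qquad
\partial_z\ip{\bD u}v=\partial_{\bz}\ip u{\bD v}.\label{cons}
\end{gather}

In this section we assume that $V_+$ and $V_-$ are positive definite
at every point. Let $T_+u=Du\,dz$ and $T_-u=\bD u\,d\bz$. On the
source of $T_\pm$ we use the squared norm $\int\ip{V_\pm u}u\,dA$. On
its target, which consists of the forms $w\,dz$ or $w\,d\bz$, we use
$4\int|w|^2dx\,dy$. Then
$$T_+^*(w\,dz)=-4(\rho V_+)^{-1}\bD w,\qquad
T_-^*(w\,d\bz)=-4(\rho V_-)^{-1}Dw,$$
and $Q(u)=\|T_\pm u\|^2-\|u\|^2$ for either sign. For forms of class
$H^1$ put
$$Q_\pm(\omega)=\|T_\pm^*\omega\|^2-\|\omega\|^2.$$

\begin{lem}\label{index}
The form $Q_\pm$ has index
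$$\nu_\pm=\ind L\pm\deg\E+r(g-1).$$
There is a subspace of codimension $\nu_\pm$ on which $Q_\pm\ge0$ and
on which $Q_\pm(\omega)=0$ implies $\omega=T_\pm T_\pm^*\omega$.
\end{lem}

\begin{proof}
The numbers $\ind L$ and $\nu_\pm$ count the eigenvalues in $[0,1)$
of the elliptic operators $T_\pm^*T_\pm$ and $T_\pm T_\pm^*$. These
operators have the same nonzero eigenvalues with the same
multiplicities. Therefore
$\ind L-\nu_\pm=\dim\ker T_\pm-\dim\ker T_\pm^*$. The operator $T_-$
is a $\bar\partial$-operator on $\E$, and $T_+$ is the conjugate of
one on $\bar\E$. By the Riemann--Roch theorem the difference equals
$\mp\deg\E+r(1-g)$. The required subspace is the orthogonal
complement of the eigenspaces of $T_\pm T_\pm^*$ with eigenvalues in
$[0,1)$.
\end{proof}

Fix a meromorphic function $h$ of degree $\delta$. After composing it
with a M\"obius transformation we may assume that it has $\delta$
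simple poles. Near a pole $p$ we use the coordinate $\zeta=1/h$ and a
unitary frame of $\E$ whose connection form vanishes at $p$.

\begin{defn}
A triple $(u,a,b)\in(\ker L)^3$ is \emph{admissible} if for each pole
$p$ there are vectors $\alpha,\beta$ and $\gamma=\gamma_p$ in
$\mathbb C^r$ such that
\begin{equation}\label{adm}
\begin{gathered}
u=\alpha\zeta^2+\beta\bar\zeta^2+O(|\zeta|^3),\\
a=-\alpha\zeta+\gamma\bar\zeta+O(|\zeta|^2),\qquad
b=\gamma\zeta-\beta\bar\zeta+O(|\zeta|^2).
\end{gathered}
\end{equation}
\end{defn}

Admissibility amounts to at most $8r$ linear conditions at each pole.
Indeed, the vanishing of $u$, $\nabla u$, $a$ and $b$ at $p$ takes
$5r$ conditions. The equation $Lu=0$ then removes the term
$|\zeta|^2$ from the Taylor expansion of $u$. The three equalities
between the remaining coefficients take $3r$ more conditions.

To a triple we assign the following sections and forms:
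\begin{gather*}
t=|h|^2u+\bar ha+hb,\\
f_+=\tfrac12h^2u+ha,\qquad \omega_+=\tfrac12h^2\,T_+u+h\,T_+a,\\
f_-=\tfrac12\bar h^2u+\bar hb,\qquad
\omega_-=\tfrac12\bar h^2\,T_-u+\bar h\,T_-b.
\end{gather*}
They depend linearly on the triple. Away from the poles,
\eqref{fact} gives $T_\pm^*\omega_\pm=f_\pm$, and
\begin{equation}\label{defect}
T_+f_+-\omega_+=(hu+a)\,dh,\qquad
T_-f_--\omega_-=(\bar hu+b)\,d\bar h.
\end{equation}

\begin{lem}\label{identity}
For an admissible triple, $t$ and $\omega_\pm$ belong to $H^1$,
$T_\pm^*\omega_\pm=f_\pm$ on $M$, and
$$Q(t)+Q_+(\omega_+)+Q_-(\omega_-)=-4\pi\sum_p|\gamma_p|^2.$$
\end{lem}

\begin{proof}
Near a pole $t=(u+\zeta a+\bar\zeta b)/|\zeta|^2$. The numerator is
smooth and equals $2\gamma|\zeta|^2+O(|\zeta|^3)$, so $t$ is
Lipschitz. The section $f_+=(u/2+\zeta a)/\zeta^2$ is bounded. So is
$\omega_+=(T_+u/2+\zeta T_+a)/\zeta^2$, because the terms
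$\pm\alpha\zeta\,d\zeta$ in the numerator cancel. The same holds for
$f_-$ and $\omega_-$. Cutting off a disc of radius $\eta$ around a
pole produces an error $O(\eta)$ in the weak form of the equation
$T_\pm^*\omega_\pm=f_\pm$. Thus this equation holds on $M$ in the
sense of distributions, and $\omega_\pm\in H^1$ by ellipticity.

Away from its poles and critical points we take $z=h$ as the
coordinate and write $\omega_+=w_+dz$, $\omega_-=w_-d\bz$. By
\eqref{prod},
$$\rho Lt=-4(u+zDu+Da+\bz\bD u+\bD b).$$
Let $M_R=\{|h|\le R\}$. The length of $\partial M_R$ tends to $0$ as
$R\to\infty$, while $t$, $\nabla t$, $f_\pm$ and $\omega_\pm$ are
bounded. Integrating by parts and using \eqref{defect}, we obtain
$Q(t)=\lim\int_{M_R}\ip{Lt}t\,dA$ and
\begin{align*}
Q_+(\omega_+)&=-4\int_M\bigl(\ip{\bD w_+}{f_+}+|w_+|^2\bigr)dx\,dy\\
&=4\lim_{R\to\infty}\int_{M_R}\ip{w_+}{zu+a}\,dx\,dy.
\end{align*}
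The formula for $Q_-$ is similar. So the sum of the three forms is
the limit of $-4\re\int_{M_R}J\,dx\,dy$, where
\begin{align*}
J={}&\ip{u+zDu+Da+\bz\bD u+\bD b}t\\
&-\ip{w_+}{zu+a}-\ip{w_-}{\bz u+b}.
\end{align*}
Expanding the products gives
\begin{align*}
J={}&|z|^2|u|^2+\tfrac12z^2\bz\ip{Du}u+\tfrac12z\bz^2\ip{\bD u}u\\
&+\bz\ip{Da}b+z\ip{\bD b}a\\
&+z\ip ua+\tfrac12z^2\ip{Du}a+|z|^2\ip{\bD u}a\\
&+\bz\ip ub+\tfrac12\bz^2\ip{\bD u}b+|z|^2\ip{Du}b.
\end{align*}
The first two lines have the same real parts as
$\partial_z(\frac12z^2\bz|u|^2)$ and $\partial_z(\bz\ip ab)$. By
\eqref{cons}, the third line equals
$$\partial_z\bigl(\tfrac12z^2\ip ua+\tfrac12z^2\bz\ip{\bD u}a\bigr)
-\partial_{\bz}\bigl(\tfrac12z^2\bz\ip u{\bD a}\bigr).$$
The fourth line is obtained from the third by exchanging $z,D,a$ with
$\bz,\bD,b$. Hence $\re J=\re(X_z+Y_{\bz})$, where
\begin{align*}
X={}&\tfrac12z^2\bz|u|^2+\bz\ip ab+\tfrac12z^2\ip ua\\
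&+\tfrac12z^2\bz\ip{\bD u}a-\tfrac12z\bz^2\ip u{Db},\\
Y={}&\tfrac12\bz^2\ip ub+\tfrac12z\bz^2\ip{Du}b
-\tfrac12z^2\bz\ip u{\bD a}.
\end{align*}

The form $X\,d\bz-Y\,dz$ is smooth at the critical points of $h$ as
well, since $\ip{\bD u}a\,d\bz$ and the three similar expressions do
not depend on the coordinate. For large $R$ the boundary of $M_R$
consists of $\delta$ circles $z=Re^{i\varphi}$, one around each pole.
By Stokes' theorem,
$$\int_{M_R}(X_z+Y_{\bz})\,dx\,dy
=\frac12\sum_p\int_0^{2\pi}(\bz X+zY)\,d\varphi.$$
We write the integrand as
\begin{align*}
\bz X+zY={}&\tfrac12\ip{|z|^2u}{|z|^2u}+\ip{\bz a}{zb}
+\tfrac12\ip{|z|^2u}{\bz a+zb}\\
&+\tfrac12\ip{z\bz^2\bD u}{\bz a}+\tfrac12\ip{z^2\bz Du}{zb}\\
&-\tfrac12\ip{|z|^2u}{z^2Db+\bz^2\bD a}.
\end{align*}
Put $\eps=e^{2i\varphi}$. By \eqref{adm}, up to errors $O(1/R)$,
\begin{gather*}
|z|^2u=\alpha\bar\eps+\beta\eps,\qquad
\bz a=\gamma-\alpha\bar\eps,\qquad zb=\gamma-\beta\eps,\\
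z\bz^2\bD u=-2\beta\eps,\qquad z^2\bz Du=-2\alpha\bar\eps,\qquad
z^2Db=\bz^2\bD a=-\gamma.
\end{gather*}
The mean values of the six terms over the circle therefore tend to
$$\tfrac12(|\alpha|^2+|\beta|^2),\quad|\gamma|^2,\quad
-\tfrac12(|\alpha|^2+|\beta|^2),\quad0,\quad0,\quad0.$$
Their sum is $|\gamma|^2$, which proves the identity.
\end{proof}

\begin{thm}\label{main}
If $V+B$ and $V-B$ are positive definite on $M$, then
$$\nul L\le\ind L+\frac r3\,(2g+8\delta-2).$$
\end{thm}

\begin{proof}
Consider the admissible triples for which $t$ is orthogonal to the
negative eigenspaces of $L$ and $\omega_\pm$ lie in the subspaces of
Lemma \ref{index}. They form a subspace of $(\ker L)^3$ of
codimension at most
$$8r\delta+\ind L+\nu_++\nu_-=3\ind L+r(2g+8\delta-2).$$
It suffices to show that this subspace is zero.

For such a triple the three terms on the left in Lemma \ref{identity}
are nonnegative, so all of them vanish. Then
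$\omega_\pm=T_\pm T_\pm^*\omega_\pm=T_\pm f_\pm$, and \eqref{defect}
gives $a=-hu$ and $b=-\bar hu$. In particular $L(hu)=0$ away from the
poles. By \eqref{prod} we get $\bD u=0$, and then $V_-u=0$ by
\eqref{fact}. Thus $u=0$ and $a=b=0$.
\end{proof}

\begin{cor}\label{cor1}
Let $\lambda_k$ lie above the field; for example, let it be a nonzero
eigenvalue of the Laplacian of any metric. Then
$$m_k\le k+2g+2\ \text{ for even }g,\qquad
m_k\le k+2g+3\ \text{ for odd }g.$$
If $M$ is hyperelliptic, then $m_k\le k+(2g+14)/3$.
\end{cor}

\begin{proof}
Take $r=1$ and $V=\lambda_k-U$, and use that $m_k$ is an integer. In
the three cases $\delta\le g/2+1$, $\delta\le(g+3)/2$ and $\delta=2$.
\end{proof}

\begin{rem}
For the Laplacian, $k=1$ and even $g\ge2$, this is the bound $2g+3$
of \cite{Se}. On the sphere with the trivial connection and $k\ge2$,
the bound of \cite{CLZ} is better by one and needs no condition on
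$U$.
\end{rem}

\section{Multiplicity and chains of Laplace transformations}

\subsection{The chain of an operator}

From now on $\E$ is a line bundle. We recall the Laplace
transformation; see \cite{NV}, and \cite{FV} for curved surfaces. A
ladder of this kind, combined with the Riemann--Roch theorem, is used
in \cite{LWX} to compare eigenvalues on spheres.

The operator $\bD$ makes $\E$ a holomorphic bundle with Chern
connection $\nabla$, and $\rho B=-2\partial_z\partial_{\bz}\log|e|^2$
for a local holomorphic frame $e$. Let $\K$ be the canonical bundle,
and suppose that $W=V+B>0$. We give $\E'=\K\otimes\E$ the metric
\begin{equation}\label{metric}
|w\,dz|^2=\frac{4|w|^2}{\rho W}
\end{equation}
and its Chern connection. Its magnetic field is
$B'=B-K+\frac12\Delta\log W$, where
$\Delta=4\rho^{-1}\partial_z\partial_{\bz}$. The Laplace transform
$L'$ of $L$ is the operator on $\E'$ whose potential is given by
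$V'-B'=W$. By \eqref{fact}, the quadratic form of $L'$ is $Q_+$. The
proof of Lemma \ref{index} for the sign $+$ uses only $V_+>0$.
Therefore
$$\ind L'=\ind L+\deg\E+g-1,$$
and $T_+$ maps $\ker L$ isomorphically onto $\ker L'$, with inverse
$T_+^*$. The construction can be reversed: an operator with $V-B>0$
is the Laplace transform of an operator on $\K^{-1}\otimes\E$.

\begin{defn}
Put $W_0=V-B$ and $W_1=V+B$, and continue this sequence in both
directions by the rule
$$W_{n+1}-2W_n+W_{n-1}=\Delta\log W_n-2K$$
as long as $W_n>0$. We say that $L$ has \emph{depth at least $j$},
where $j\ge1$, if $W_{1-j},\dots,W_j$ are defined and positive on
$M$.
\end{defn}

Depth at least $1$ is the hypothesis of Theorem \ref{main}. If the
depth is at least $j$, there are operators $L_n$ on $\K^n\otimes\E$,
$|n|\le j$, with $L_0=L$ and $L_{n+1}=L_n'$. Their potentials and
fields satisfy $V_n-B_n=W_n$ and $V_n+B_n=W_{n+1}$. Let $Q_n$ be the
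quadratic form of $L_n$. Since $\deg\K=2g-2$,
\begin{equation}\label{indn}
\ind L_n=\ind L+n\deg\E+n^2(g-1).
\end{equation}
The isomorphisms of the kernels take $u\in\ker L$ to sections
$u^{(n)}\in\ker L_n$ such that, for $-j\le n<j$,
\begin{equation}\label{ladder}
Du^{(n)}\,dz=u^{(n+1)},\qquad
\bD u^{(n+1)}=-\tfrac14\rho W_{n+1}u^{(n)}\,dz.
\end{equation}

For $u,v\in\ker L$ define the functions and $1$-forms
$$G_n=\ip{u^{(n)}}{v^{(n)}},\qquad
\theta_n=\ip{u^{(n)}}{\bD v^{(n)}}\,dz
+\ip{\bD u^{(n)}}{v^{(n)}}\,d\bz.$$
From \eqref{metric} and \eqref{ladder} we get
$$\theta_{n+1}=-\ip{Du^{(n)}}{v^{(n)}}\,dz
-\ip{u^{(n)}}{Dv^{(n)}}\,d\bz.$$
Together with \eqref{cons} this gives
\begin{equation}\label{theta}
d\theta_n=0,\qquad\theta_n-\theta_{n+1}=dG_n.
\end{equation}

\subsection{Test sections along the chain}

Let $L$ have depth at least $j$. Let $I$ be the set of pairs of
integers $\alpha=(\alpha_1,\alpha_2)$ such that
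$$0\le\alpha_1,\alpha_2\le2j,\qquad
e_\alpha:=\alpha_1+\alpha_2-2j\ge1.$$
For $1\le e\le2j$ there are $2j+1-e$ pairs with $e_\alpha=e$. Hence
\begin{equation}\label{count}
|I|=j(2j+1),\qquad\sum_{\alpha\in I}e_\alpha=\frac{2j+2}3\,|I|.
\end{equation}
For $|n|\le j$ put
$$t_{n\alpha}=\partial_z^{\,j-n}\partial_{\bz}^{\,j+n}
(z^{\alpha_1}\bz^{\alpha_2}).$$
This is zero or a monomial of degree $e_\alpha$, and
\begin{equation}\label{chain}
\partial_zt_{-j,\alpha}=0,\qquad
\partial_{\bz}t_{n\alpha}=\partial_zt_{n+1,\alpha},\qquad
\partial_{\bz}t_{j\alpha}=0.
\end{equation}
We pull these polynomials back to $M$ by $z=h$, where $h$ is the
function of Section 1.

\begin{lem}\label{identity2}
Let $u_\alpha\in\ker L$, $\alpha\in I$, and suppose that each
$u_\alpha$ vanishes to order at least $e_\alpha+j+1$ at every pole of
$h$. Then the sections
$$s_n=\sum_{\alpha\in I}t_{n\alpha}u_\alpha^{(n)},\qquad|n|\le j,$$
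are Lipschitz, and $\sum_{n=-j}^jQ_n(s_n)=0$.
\end{lem}

\begin{proof}
The section $u^{(n)}$ is obtained from $u$ by a differential operator
of order $|n|\le j$. So $u_\alpha^{(n)}$ vanishes to order at least
$e_\alpha+1$ at the poles, and $s_n$ is Lipschitz. By \eqref{fact},
$Q_n(s_n)=2i\int_M\Phi_n$, where
$$\Phi_n=\bigl(|\bD s_n|^2-\tfrac14\rho W_n|s_n|^2\bigr)
dz\wedge d\bz.$$

Fix $\alpha,\beta\in I$. Let $G_n$ and
$\theta_n=\theta_n'dz+\theta_n''d\bz$ correspond to the pair
$u_\alpha,u_\beta$, and put
$$N_n=\partial_{\bz}t_{n\alpha}\,
\overline{\partial_{\bz}t_{n\beta}},\qquad
\sigma_n=\bar t_{n\beta}\,dt_{n\alpha}.$$
We have
$\partial_z\theta_n''=\ip{\bD u_\alpha^{(n)}}{\bD u_\beta^{(n)}}
-\frac14\rho W_nG_n$. Therefore the contribution of the pair
$(\alpha,\beta)$ to the coefficient of $dz\wedge d\bz$ in $\Phi_n$ is
$$N_nG_n+(\partial_{\bz}t_{n\alpha})\bar t_{n\beta}\theta_n'
+t_{n\alpha}(\partial_z\bar t_{n\beta})\theta_n''
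+t_{n\alpha}\bar t_{n\beta}\,\partial_z\theta_n''.$$
As a $2$-form, this contribution equals
\begin{equation}\label{term}
G_nN_n\,dz\wedge d\bz+\theta_n\wedge\sigma_n
+d(t_{n\alpha}\bar t_{n\beta}\theta_n''\,d\bz).
\end{equation}

By \eqref{chain}, $d\sigma_n=(N_n-N_{n-1})\,dz\wedge d\bz$, where
$N_{-j-1}=0$. Thus the forms $S_n=\sigma_{-j}+\dots+\sigma_n$ satisfy
$dS_n=N_n\,dz\wedge d\bz$. Since $N_j=0$, the polynomial form $S_j$
is closed on $\mathbb C$. So $S_j=dP$, where $P$ is a homogeneous
polynomial in $z,\bz$ of degree $e_\alpha+e_\beta$. Summation by
parts and \eqref{theta} give
$$\sum_{n=-j}^j\theta_n\wedge\sigma_n
=\sum_{n=-j}^{j-1}dG_n\wedge S_n-d(P\theta_j).$$
Hence the sum of \eqref{term} over $n$ is the differential of the
form
$$\sum_{n=-j}^{j-1}G_nS_n-P\theta_j
+\sum_{n=-j}^jt_{n\alpha}\bar t_{n\beta}\theta_n''\,d\bz,$$
which is smooth away from the poles. Let $e=e_\alpha+e_\beta$. Near a
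pole $G_n=O(|\zeta|^{e+2})$, $\theta_n=O(|\zeta|^{e+1})$ and
$S_n=O(|\zeta|^{-e-1})$, while $P$ and $t_{n\alpha}\bar t_{n\beta}$
are $O(|\zeta|^{-e})$. The form is therefore $O(|\zeta|)$, and the
integral of its differential is zero. It remains to sum over $\alpha$
and $\beta$.
\end{proof}

\subsection{The bound}

\begin{thm}\label{deep}
If $L$ has depth at least $j$, then
$$\nul L\le\frac{\ind L}j+\frac{(j+1)(g-1)+(10j+7)\delta}3.$$
\end{thm}

\begin{proof}
The lowest term in the Taylor expansion of an element of $\ker L$ is
a harmonic polynomial. So vanishing to order at least $N$ at a point
takes at most $2N-1$ linear conditions. Consider the families
$(u_\alpha)\in(\ker L)^I$ that satisfy the hypothesis of Lemma
\ref{identity2} and for which each $s_n$ is orthogonal to the
negative eigenspaces of $L_n$. By \eqref{indn} and \eqref{count},
they form a subspace of codimension at most
\begin{multline*}
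\delta\sum_{\alpha\in I}(2e_\alpha+2j+1)+\sum_{n=-j}^j\ind L_n\\
=|I|\Bigl(\frac{(10j+7)\delta}3+\frac{\ind L}j
+\frac{(j+1)(g-1)}3\Bigr).
\end{multline*}
We show that this subspace is zero. For a family in it all $Q_n(s_n)$
are nonnegative. By Lemma \ref{identity2} they vanish, and hence
$L_ns_n=0$ for every $n$.

Suppose that the family is not zero. Let $l\ge1$ be the largest value
of $\alpha_2$ for which some $u_\alpha\ne0$, and take $n=l-j$. Then
$t_{n\alpha}=0$ if $\alpha_2<l$, and $t_{n\alpha}$ is a nonzero
multiple of $z^{e_\alpha}$ if $\alpha_2=l$. Thus
$$s_n=zv_1^{(n)}+\dots+z^ev_e^{(n)},$$
where $v_1,\dots,v_e\in\ker L$, $v_e\ne0$ and $1\le e\le l$. We work
on the dense open set where $z=h$ is a local coordinate. We claim
that
\begin{equation}\label{descent}
\sum_{c=1}^e(\partial_z^\mu z^c)\,v_c^{(n-\mu)}=0,
\qquad1\le\mu\le e.
\end{equation}
These sections are defined, since $n-e\ge-j$. For $\mu=1$ the claim
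follows from $L_ns_n=0$ by \eqref{prod} and \eqref{ladder}. Assume it
for some $\mu<e$. Applying $\bD$ and using \eqref{ladder}, we get
$\sum_c(\partial_z^\mu z^c)v_c^{(n-\mu-1)}=0$. Now apply $D$. By
\eqref{ladder} and \eqref{descent}, the terms in which $D$ falls on
the sections sum to zero. The remaining terms give the claim for
$\mu+1$.

For $\mu=e$, equation \eqref{descent} says that $v_e^{(n-e)}=0$.
Hence $v_e=0$, a contradiction.
\end{proof}

\begin{cor}\label{cor2}
Let $\lambda_k$, $k\ge1$, be an eigenvalue of the Laplacian.

1) If $\lambda_k>2\max K$, in particular if $K\le0$, then
$$m_k\le\frac k2+g-1+9\delta.$$

2) If $K$ is constant and nonpositive, then
$$m_k\le\sqrt{8k(g+3)}+4(g+3).$$
\end{cor}

\begin{proof}
Here $W_0=W_1=\lambda_k$ and $W_{-1}=W_2=\lambda_k-2K$. In the first
case Theorem \ref{deep} applies with $j=2$. In the second case
$W_n=\lambda_k-n(n-1)K>0$ for all $n$. Since $\delta\le(g+3)/2$, the
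theorem gives $m_k\le k/j+(2j+2)(g+3)$ for every $j\ge1$. Take
$j=\lceil\sqrt{k/(2g+6)}\,\rceil$.
\end{proof}

\begin{rem}
These bounds do not involve the injectivity radius or a lower bound
on the curvature. For fixed $k$, estimates sublinear in $g$ are known
under additional geometric assumptions \cite{LM,HWZ}.
\end{rem}

\section{Examples}

Let $K$ be constant and $U=0$. Let $\E$ be a line bundle of degree
$q$ with the constant field $B=2\pi q/\operatorname{Area}(M)$. Fix
$j\ge1$. We assume that $q\ge0$ if $g=0$, and that $q>(j+1)(2g-2)$ if
$g\ge1$. In the latter case $B>j|K|$ by the Gauss--Bonnet theorem.
Consider the classical Landau level (see \cite{FV})
$$V=\lambda=(2j+1)B+j(j+1)K.$$
For this operator
$$W_n=(n+j)\bigl(2B+(j+1-n)K\bigr).$$
So the depth is at least $j$, and $W_{-j}=0$. By \eqref{fact}, the
operator $L_{-j}$ is nonnegative and its kernel consists of the
holomorphic sections of $\K^{-j}\otimes\E$. This bundle has degree
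greater than $2g-2$. The Riemann--Roch theorem and \eqref{indn} give
\begin{equation}\label{landau}
\nul L=q+(2j+1)(1-g),\qquad\ind L=jq+j^2(1-g).
\end{equation}
Thus
$$\nul L=\frac{\ind L}j+(j+1)(1-g).$$
Since $q$ can be arbitrarily large, the coefficients of $\ind L$ in
Theorems \ref{main} and \ref{deep} are optimal in every conformal
class.

\begin{thm}
Let $\mu(g,k)$ be the largest multiplicity of an eigenvalue
$\lambda_k$ lying above the field, over all metrics, line bundles,
connections and potentials on the closed orientable surface of genus
$g$. Then
$$\mu(0,k)=k+2\qquad\text{for all }k\ge1,$$
and for $g\ge1$ and $k>3g-3$,
$$k+2-2g\le\mu(g,k)\le k+2g+3.$$
\end{thm}

\begin{proof}
The upper bounds are in Corollary \ref{cor1}. For the lower bounds
take $j=1$ and $q=k+g-1$ in \eqref{landau}. Then $\ind L=k$ and
$\nul L=k+2-2g>0$, so the level is $\lambda_k$. It lies above the
field because $W_0,W_1>0$.
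\end{proof}

The strict inequality $\lambda>U+|B|$ cannot be relaxed to a weak
one. On the round sphere the lowest eigenvalue in the constant field
is $\lambda_0=B$, and its multiplicity $q+1$ is unbounded.

For the Laplacian itself, Corollary \ref{cor1} is an equality at
$k=1$ on the round sphere, where $m_1=3$, and on the flat equilateral
torus, where $m_1=6$. We do not determine the best coefficient of $k$
for the Laplacian alone, and the method does not cover non-orientable
surfaces. The table lists the upper bounds for $m_k$, $k\ge2$, for
the Laplacian in small genus.

\bigskip

\begin{center}
\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|ccccc}
genus & 0 & 1 & 2 & 3 & 4\\
\hline
\cite{CLZ}, \cite{Na} & $k+1$ & $2k+4$ & $2k+7$ & $2k+11$ & $2k+15$\\
Corollary \ref{cor1} & $k+2$ & $k+5$ & $k+6$ & $k+9$ & $k+10$\\
if $\lambda_k>2\max K$ & $\frac k2+8$ & $\frac k2+18$ & $\frac k2+19$
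& $\frac k2+29$ & $\frac k2+30$
\end{tabular}
\end{center}

\medskip

\end{document}
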